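\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{para}[thm]{}
\newtheorem{question}[thm]{Question}

\newcommand{\hh}{\hat h}
\newcommand{\bL}{\bar L}
\newcommand{\bM}{\bar M}
\newcommand{\bP}{\bar P}
\newcommand{\bD}{\bar D}
\newcommand{\kk}{\mathbf k}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\alg}{^{alg}}
\newcommand{\e}{\varepsilon}

\title{Modularity and descent for small points\\ in algebraic dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Zilber dichotomy for points of small canonical height. Over a number field these points are always modular: if the members of arbitrarily small height are dense in a family of subvarieties, then only finitely many members pass through a general point of their union. This holds for every polarized endomorphism, in every dimension and codimension. For abelian varieties it is the theorem of Ullmo and Zhang. Over a function field of characteristic $0$ the constant field is the only obstruction, and a strongly primitive system either is modular or descends.

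We also bound, in terms of the degree alone, the number of subvarieties of height zero needed to cover the preperiodic points of a subvariety of a given system.
\end{abstract}

\section{Introduction}

Let $f$ be an endomorphism of a projective variety $X$, polarized by an ample line bundle $L$, so that $f^*L\cong L^{\otimes d}$ with $d>1$. Which subvarieties contain a dense set of preperiodic points, or of points of arbitrarily small canonical height? The answer first proposed by Zhang, the preperiodic ones, is false \cite{GTZ}. Its corrected forms, the dynamical Manin--Mumford and Bogomolov conjectures, remain open in general.

Chatzidakis and Hrushovski \cite{CH} applied the Zilber dichotomy to algebraic dynamics. Their Theorem 1.4 says that, unless a fixed field intervenes, the dimension of a family of difference subvarieties is at most the codimension of its members. This leads to their descent theorem for orbits of bounded height. The modularity in question is a property of the equation $\sigma(x)=f(x)$, and they point out that the arithmetic side of the subject lay outside the model theory then available. A framework for it now exists \cite{BDHS}, and Hrushovski has raised the possibility of a trichotomy there \cite{H3}.

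We prove the dichotomy for the condition that the height be small, over number fields and over function fields of characteristic $0$. It gives a statement of Bogomolov type that is true for all polarized systems over a number field, including the counterexamples of \cite{GTZ}. It does not decide whether an isolated subvariety of height zero is special, so the dynamical Bogomolov conjecture itself is not settled here. Our constants are ineffective and depend on $f$.

\begin{para}{\bf Heights and families.}
Throughout, $F$ is a number field, or the function field of a curve over an algebraically closed field $k$ of characteristic $0$. Put $K=F\alg$. Varieties are irreducible, and defined over $K$ unless another field is named. Fix a polarized system $(X,f)$ of dimension $n>0$ and a projective embedding of $X$. Write $\hh$ for the canonical height of points and subvarieties of the powers $X^m$ \cite{Z2}. A subvariety has height zero exactly when, for each $\e>0$, its points of height $<\e$ are Zariski dense. Preperiodic points have height zero, and periodic points are dense in $X$ \cite{Fk}.

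A \emph{family} $(Z_s)_{s\in S}$ is given by an irreducible locally closed subset $S$ of the Hilbert scheme whose points are subvarieties, say of dimension $l$. It \emph{sweeps out} the closure $Y$ of $\bigcup Z_s$. Always $\dim S+l\ge\dim Y$. We call the family a \emph{web} if equality holds, that is, if finitely many members pass through a general point of $Y$. We call it \emph{small} if $\{s:\hh(Z_s)<\e\}$ is dense in $S$ for every $\e>0$.
\end{para}

\begin{para}{\bf Modularity.}
The following is the counterpart for heights of \cite[Theorem 1.4]{CH}.
\end{para}

\begin{thm}\label{mod}
Let $F$ be a number field. Then every small family of subvarieties of $X$ is a web. In other words, if $\dim S+l>\dim Y$, there is $\e>0$ such that $\hh(Z_s)\ge\e$ on a dense open subset of $S$.
\end{thm}

Suppose $X$ is an abelian variety and $\hh(Z)=0$. The translates of $Z$ by torsion points show that the family of all translates is small. This family has dimension $n-\dim\operatorname{Stab}(Z)$, so it is a web only if $Z$ is a coset. Thus Theorem \ref{mod} extends the theorem of Ullmo and Zhang \cite{Ul,Z3} to systems with no group law.

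For split maps of $(\Pp^1)^n$ a full classification is known, by Ghioca, Nguyen and Ye \cite{GNY}, and by Mavraki and Schmidt \cite{MS} over function fields. See \cite{JY,GT} for recent work on uniformity in families of maps. We know of no earlier result of this kind that applies to every polarized system in every codimension.

\begin{para}{\bf Uniformity.}
The next result holds over both kinds of field. It is a form of Zhang's inequality in which the exceptional set has bounded degree.
\end{para}

\begin{thm}\label{unif}
For every $d_0$ there are $c>0$ and $N$ with the following property. If $Z\subseteq X$ has degree at most $d_0$, then
\[ \{x\in Z(K):\hh(x)<c\,\hh(Z)\} \]
lies on a hypersurface of degree $N$ that does not contain $Z$.
\end{thm}

\begin{cor}\label{cor}
For every $d_0$ there are $N$ and $\e>0$ such that:
\begin{itemize}
\item[(1)] The preperiodic points of any $Z\subseteq X$ of degree at most $d_0$ lie in at most $N$ subvarieties of $Z$, each of height zero and of degree at most $N$.
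\item[(2)] If $F$ is a number field, the subvarieties of degree at most $d_0$ and height $<\e$ belong to finitely many small webs. A curve of degree at most $d_0$ outside these webs has at most $N$ points of height $<\e$.
\end{itemize}
\end{cor}

\begin{proof}
(1) follows from Theorem \ref{unif} by induction on $\dim Z$. For (2), take the closure of $\{Z:\hh(Z)<\e\}$ in the parameter space of subvarieties of degree at most $d_0$. These closures stabilize as $\e$ decreases, and the components of the limit are small families. Apply Theorems \ref{mod} and \ref{unif}, and decrease $\e$.
\end{proof}

\begin{para}{\bf Modularity and descent.}
Over a function field Theorem \ref{mod} fails for systems defined over $k$, since all constant subvarieties have height zero. Say $(X,f)$ \emph{descends} if it is birationally conjugate over $K$ to a dynamics defined over $k$. Call $(X,f)$ \emph{strongly primitive} if there is no web sweeping out $X$, with $0<l<n$, whose general member is mapped to a member by some iterate of $f$.
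\end{para}

\begin{thm}\label{desc}
Let $F$ be a function field and $(X,f)$ strongly primitive. Then either $(X,f)$ descends, or for every $m$, every small family in $X^m$ whose union dominates each factor is a web.
\end{thm}

For a simple abelian variety with multiplication by $2$, this is the corresponding case of the geometric Bogomolov conjecture \cite{CGHX,XY}. For general systems that conjecture was formulated by Gauthier and Vigny \cite{GV}.

For strongly primitive systems we can say more. A \emph{correspondence} is a subvariety of a product of two varieties that is dominant and generically finite over each. Say $(X,f)$ is of \emph{group type} if there is a correspondence of height zero between $X$ and the product of a torus and an abelian variety, with their canonical heights. Power maps and Latt\`es maps are examples.

\begin{thm}\label{triv}
Let $(X,f)$ be strongly primitive and not of group type. If $F$ is a function field, assume that $(X,f)$ does not descend.
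\begin{itemize}
\item[(1)] For every $d_0$ there are $N$, $\e>0$ and a proper closed set $Y\subset X$ such that each proper subvariety of $X$ of degree at most $d_0$ has at most $N$ points of height $<\e$ outside $Y$.
\item[(2)] A subvariety of $X^m$ of height zero that dominates each factor is a component of an intersection of pullbacks of correspondences of height zero in $X\times X$.
\end{itemize}
\end{thm}

\begin{para}{\bf The dichotomy.}
Theorems \ref{mod}, \ref{desc} and \ref{triv} come from one statement, which involves no dynamics. Let $\Sigma$ be the structure formed by the points of infinitesimal height in a nonstandard extension of $K$, with the relations given by subvarieties over $K$; see \S\ref{sec:small}. Let $\kk\subseteq\Pp^1$ be the set of points of infinitesimal Weil height.
\end{para}

\begin{thm}\label{dich}
$\Sigma$ eliminates quantifiers and is totally transcendental, with all types of finite rank. Every minimal type is locally modular or non-orthogonal to $\kk$. If $F$ is a number field, $\Sigma$ is one-based.
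\end{thm}

The proof rests on two facts about heights, established in \S\ref{sec:zero}. The first is that smallness specializes: in a variety of height zero, the fiber over a small point is small, outside a fixed closed subset. This gives quantifier elimination. The second is that certain ramification divisors have height zero, so that $\Sigma$ detects tangency. In \S\ref{sec:tang} we apply this to a rich family of plane curves. The slopes of these curves generate a multiplicative group of bounded height, which must lie in $\kk$.

The general plan follows Hrushovski's proofs of the Mordell--Lang and Manin--Mumford conjectures \cite{H1,H2}. Composing slopes to obtain a group goes back to Zilber and Rabinovich; see \cite{HS}. The use of ramification in codimension one to exclude higher dimensional minimal sets is Castle's idea \cite{Ca}. On the arithmetic side the main tool is Yuan's inequality \cite{Yu}. Contracted subvarieties play a related role in \cite{Ul,Z3,XY}, and the last step in the proof of Theorem \ref{unif} is borrowed from \cite{DGH}.

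\section{Varieties of height zero}\label{sec:zero}

\begin{para}{\bf Height varieties.}
Adelic line bundles are those of \cite{Z2}, defined over finite extensions of $F$. Such a bundle is \emph{nef} if it is a uniform limit of nef model metrics. Intersection numbers of nef bundles are non-negative on every subvariety. We normalize intersection numbers and sums over places to be invariant under finite extension. Bars distinguish arithmetic from geometric intersection numbers, and we omit pullbacks from the notation.

A \emph{height variety} is a projective variety $V$ with a nef adelic line bundle $\bL$ and a dense open set $V^\circ$, such that $L$ is big on every subvariety meeting $V^\circ$. Such a $V^\circ$ exists whenever $L$ is big. Only subvarieties meeting $V^\circ$ are considered. Products of height varieties are height varieties, with the sum of the bundles. The system $X$ is a height variety, with $X^\circ=X$ and its canonical bundle metric. For $Z$ of dimension $l$ put
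\[ h(Z)=\frac{\bL^{l+1}\cdot Z}{(l+1)\,L^l\cdot Z}. \]
We use the following known results.

\medskip\noindent
(H1) \emph{Zhang's inequalities} (\cite{Z2}, \cite[Theorem 5.3.3]{YZ}). The essential minimum of $h$ on $Z$ lies between $h(Z)$ and $(l+1)h(Z)$.

\medskip\noindent
(H2) \emph{Yuan's inequality.} Let $\bar A,\bar B$ be nef on a smooth $V$ of dimension $n$, all defined over a finite extension $F'$ of $F$. For a section $s$ of $m(A-B)$ over $F'$ put $\lambda(s)=-\sum_v\log\|s\|_{v,\sup}$. For infinitely many $m$, these sections have a basis $(s_i)$ with
\[ \sum_i\lambda(s_i)\ \ge\ \frac{m^{n+1}}{(n+1)!}\bigl(\bar A^{n+1}-(n+1)\bar A^n\bar B\bigr)-o(m^{n+1}). \]
Over number fields this is \cite[Theorem 2.2]{Yu} together with Minkowski's second theorem. Over function fields it follows from the algebraic Morse inequality \cite{An} for $h^0-h^1$ on a model, and Riemann--Roch on the base curve. In both cases one passes from models to adelic metrics by uniform approximation.

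\medskip\noindent
(H3) \emph{Equidistribution} (\cite{Yu}, \cite[\S5.4]{YZ}). Let $W$ be smooth of dimension $w$, and $\bP$ nef with $P$ big. Let $(x_i)$ be a generic net with $h_{\bP}(x_i)\to0$. If $\bD$ is a difference of nef bundles, then $h_{\bD}(x_i)\to\bP^w\bD/P^w$. At each place $v$ the Galois orbits of the $x_i$ converge to $\mu_v=c_1(\bP)^w_v/P^w$. If $\bD$ is a metrization of $\mathcal O(E)$ for a prime divisor $E$, the induction formula \cite{CT} reads
\[ \frac{\bP^w\cdot E}{P^w}=\frac{\bP^w\bD}{P^w}+\sum_v\int\log\|1_E\|_v\,d\mu_v . \]
Hence \emph{the ratio $\bP^w\cdot E/P^w$ depends only on $E$ and the net}.

\medskip\noindent
(H4) \emph{Deligne pairing} (\cite[Theorem 4.1.3]{YZ}). Let $\pi:W\to S$ be a flat morphism of projective varieties, of relative dimension $l$, with $S$ normal. Let $\bP$ be nef on $W$. There is a nef $\bM$ on $S$, of class $\pi_*(P^{l+1})$, with
\[ h_{\bM}(s)=\bP^{l+1}\cdot W_s,\qquad \bM\cdot\bL^{\dim S}=\bP^{l+1}\cdot\bL^{\dim S} \]
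for all $s\in S(K)$ and all nef $\bL$ on $S$.
\end{para}

\begin{lem}\label{compare}
Let $\bL,\bM$ be nef on a projective variety $V$ of dimension $n$, with $L$ big. Assume $\bL^{n+1}=\bL^n\bM=0$. Then $h_{\bM}\le c\,h_{\bL}$ on a dense open subset of $V$, for some $c$.
\end{lem}

\begin{proof}
We may assume $V$ smooth. Choose an integer $c$ with $cL-M$ big. Let $\bD$ be a positive multiple of $c\bL-\bM$ whose sections define an embedding on a dense open set $U$. We show that $h_{\bD}(y)\ge0$ for all $y\in U(K)$. Work over a finite extension of $F$ over which everything, including $y$, is defined.

If $s$ is a section of $mD$ and $s(x)\neq0$, the product formula gives $\lambda(s)\le m\,h_{\bD}(x)$. Now $h_{\bM}\ge0$, and the essential minimum of $h_{\bL}$ is $0$ by (H1). So $\lambda(s)\le0$ for all $s\ne0$. By (H2), for infinitely many $m$ there is a basis with $\sum\lambda(s_i)\ge-o(m^{n+1})$. Given $\e>0$, all but $o(m^n)$ of its members therefore satisfy $\lambda(s_i)\ge-\e m$.

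Let $0<\eta<1$. The sections of $mD$ separate $m$-jets at $y$. So those vanishing at $y$ to order greater than $\eta m$ form a subspace of codimension at least $(\eta m)^n/n!$. For suitable large $m$ we thus find a section $s$ with $\lambda(s)\ge-\e m$ and order at most $\eta m$ at $y$.

Fix local coordinates $z$ and a local generator $e$ of $D$ at $y$. Write $s=e^m\sum g_\alpha z^\alpha$, and choose $g_\alpha\ne0$ with $|\alpha|\le\eta m$. On a $v$-adic polydisc $\Delta_v$ of radius $\rho_v\le1$ around $y$, Cauchy's inequality gives
\[ |g_\alpha|_v\,\rho_v^{|\alpha|}\le\|s\|_{v,\sup}\ \sup_{\Delta_v}\|e\|_v^{-m}. \]
At almost all places we can take $\rho_v=1$, with $\|e\|_v=1$ on the open polydisc. At the others, choose $\rho_v$ so small that the total oscillation of the functions $\log\|e\|_v$ is at most $\e$. These radii depend on $y$ and $\e$, but not on $\eta$ or $m$. The product formula for $g_\alpha$ now gives
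\[ 0\le-\lambda(s)+m\,(h_{\bD}(y)+\e)+\eta m\sum_v\log\rho_v^{-1}. \]
Hence $h_{\bD}(y)\ge-2\e-\eta\sum_v\log\rho_v^{-1}$. Let $\eta\to0$, and then $\e\to0$.
\end{proof}

\begin{prop}\label{fiber}
Let $V,V'$ be height varieties, and $W\subseteq V\times V'$ a subvariety of height zero, with image $V_1$ in $V$. Then $h(V_1)=0$. Moreover there are $c$ and a dense open $U\subseteq V_1$ such that $h(Z)\le c\,h(y)$ for every $y\in U(K)$ and every component $Z\subseteq V'$ of the fiber $W_y$.
\end{prop}

\begin{proof}
The first assertion follows from (H1). Let $n=\dim V_1$ and $l=\dim W-n$. After a birational modification, $W\to V_1$ is flat with normal base. Apply (H4) to the bundle $\bL'$ of $V'$, obtaining $\bM$. The number $\bM\bL^n=\bL'^{\,l+1}\bL^n\cdot W$ is one of the non-negative terms in the expansion of $(\bL+\bL')^{n+l+1}\cdot W=0$. So it vanishes, and Lemma \ref{compare} gives $h_{\bM}\le c\,h_{\bL}$ on a dense open set. For general $y$, each component $Z$ of $W_y$ meets $V'^\circ$. It then satisfies $L'^{\,l}\cdot Z\ge1$ and $\bL'^{\,l+1}\cdot Z\le h_{\bM}(y)$.
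\end{proof}

\begin{proof}[Proof of Theorem \ref{unif}]
The subvarieties of degree at most $d_0$ form finitely many families. By noetherian induction, it suffices to treat the members of one family $(Z_s)$ with $s$ in a dense open subset of $S$.

Let $W_m\subseteq X^m$ be the closure of $\bigcup_sZ_s^m$. For large $m$, a general point of $W_m$ lies on exactly one $Z_s^m$, and $s$ is a rational function of that point. We claim that for some such $m$ there are $c$ and a dense open $U\subseteq W_m$ with
\begin{equation}\label{eq:ineq}
\hh(Z_s)\le c\,(\hh(x_1)+\dots+\hh(x_m))\quad\text{for }(x_1,\dots,x_m)\in U\cap Z_s^m .
\end{equation}
If all the $W_m$ have height zero, apply Proposition \ref{fiber} to $W_{m+1}\to W_m$, whose general fibers are the $Z_s$. Otherwise $\hh(W_m)>0$ for all large $m$. Then $\sum\hh(x_i)$ is bounded below by a positive constant on a dense open set, by (H1). By (H4), $\hh(Z_s)$ is a Weil height of $s$. It is therefore $O(1+\sum\hh(x_i))$ on a dense open set, and \eqref{eq:ineq} follows again.

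Choose a form $Q$ of multidegree $(N,\dots,N)$ that vanishes on $W_m\setminus U$ but not on $W_m$. For general $s$ it does not vanish on $Z_s^m$. By \eqref{eq:ineq} it vanishes on $\Gamma^m$, where
\[ \Gamma=\{x\in Z_s(K):\hh(x)<\hh(Z_s)/mc\}. \]
Suppose restriction to $\Gamma$ were injective on the space of forms of degree $N$ on $Z_s$. Then restriction to $\Gamma^m$ would be injective on its $m$-th tensor power, a contradiction. So some form of degree $N$ vanishes on $\Gamma$ and not on $Z_s$.
\end{proof}

\begin{para}{\bf Divisors.}
Proposition \ref{fiber} says nothing about exceptional fibers. The next lemma covers the ones we need.
\end{para}

\begin{lem}\label{divisor}
Let $\pi:W\to V$ be a surjective morphism of projective varieties of dimensions $w$ and $n$, with $W$ smooth. Let $\bP$ and $\bL$ be nef on $W$ and $V$, with $P$ and $L$ big. Assume that $h_{\bP}(x_i)+h_{\bL}(\pi x_i)\to0$ along some generic net in $W$. Let $E\subset W$ be a prime divisor. Suppose that $\pi(E)$ either has codimension at least $2$, or is a divisor with $\bL^n\cdot\pi(E)=0$. Then $\bP^w\cdot E=0$.
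\end{lem}

\begin{proof}
For an integer $t\ge0$ put $\bP_t=\bP+t\bL$. By (H3) the ratio $\bP_t^w\cdot E/P_t^w$ is independent of $t$. The denominator is a polynomial of degree $n$ in $t$, since $L^nP^{w-n}>0$. By the projection formula and the hypothesis on $\pi(E)$, we have $\bL^j\bP^{w-j}\cdot E=0$ for $j\ge n$. So the numerator has degree less than $n$, and the ratio is $0$.
\end{proof}

\begin{prop}\label{ram}
Let $V,S$ be height varieties. Let $W\subseteq V\times S$ have height zero, and be dominant and generically finite over $S$. Let $E\subset W$ be a subvariety of codimension one. Assume that its generic point is a smooth point of $W$ lying over a smooth point of $S$, and that $W\to S$ is not \'etale there. If the image of $E$ in $V$ has height zero, then so does $E$.
\end{prop}

\begin{proof}
If the image of $E$ in $S$ has codimension at least $2$, apply Lemma \ref{divisor} to a resolution of $W$ and its map to $S$.

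Otherwise $E$ is ramified over $S$, with index greater than $1$. Let $W'$ be the normalization of $W$ in the Galois closure of $K(W)/K(S)$. Let $E'$ be a prime divisor of $W'$ above $E$, and $p:W'\to V$ the projection. The inertia group of $E'$ over $S$ contains an element $\tau$ that does not fix $K(W)$ pointwise. Then $p\tau\ne p$, because $K(W)$ is generated over $K(S)$ by the coordinates of $p$. On the other hand $p\tau=p$ on $E'$.

Let $V_2\subseteq V\times V$ be the image of $(p,p\tau)$. It is not contained in the diagonal. The image of $E'$ in $V_2$ is the diagonal copy of $p(E')$, so it is a proper subvariety of height zero.

Take a generic net in $S$ with heights tending to $0$, and lift it to $W'$. By Proposition \ref{fiber}, the heights of its images under both $p$ and $p\tau$ tend to $0$. So Lemma \ref{divisor} applies to a resolution of $W'$, its map to $V_2$, and the pullback $\bP$ of the bundle of $W$. We get $\bP^{\dim W}\cdot E'=0$. Since $E'\to E$ is finite, $h(E)=0$.
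\end{proof}

\section{The structure of small points}\label{sec:small}

\begin{para}{\bf Small tuples and flats.}
Equip $(K,\mathbb R)$ with the height functions on the points and on the Hilbert schemes of all height varieties. Let $(K^*,\mathbb R^*)$ be a $\kappa$-saturated elementary extension, with $\kappa$ larger than the language. Parameter sets have size less than $\kappa$. Write $t\approx0$ if $t$ is infinitesimal. For a height variety $V$ let
\[ \Sigma(V)=\{a\in V^\circ(K^*):h(a)\approx0\}. \]
Its elements are the \emph{small tuples}. Note that $\Sigma(V\times V')=\Sigma(V)\times\Sigma(V')$. Let $\Sigma$ be the ordinary first order structure with these sorts, and with a relation for each $K$-constructible subset of a product of sorts. Put $\kk=\Sigma(\Pp^1)$, for the Weil height.

A \emph{flat} is a field $C=K(b)\alg$ with $b$ small. If $b'$ is any tuple from $C$, then $(b,b')$ is again small: pull the bundle back to a projective model of $K(b,b')$. So finitely many objects defined over a flat may always be taken to be defined over $K(b)$. We write $\delta$ for transcendence degree. A subvariety defined over a flat $C$ is \emph{small} if it has a point in $\Sigma$ that is generic over $C$.
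\end{para}

\begin{lem}\label{ext}
(1) Let $Z$ be a subvariety defined over $C=K(b)\alg$, with $b$ small. Let $W$ be the $K$-locus of $(b,z)$, for a generic point $z$ of $Z$ over $C$. The following are equivalent: $Z$ is small; $h(W)=0$; $h(Z)\approx0$; $Z$ has points in $\Sigma$ that are generic over any given parameter set.

(2) If $Z$ is a subvariety over $K^*$ with $h(Z)\approx0$, then its Hilbert point is a small tuple.
\end{lem}

\begin{proof}
(1) If $z$ can be taken in $\Sigma$, then by transfer the essential minimum of $W$ is $0$. So $h(W)=0$. If $h(W)=0$, then $h(Z)\le c\,h(b)\approx0$ by Proposition \ref{fiber} and transfer, since $Z$ is a component of $W_b$. If $h(Z)\approx0$, the last condition follows from (H1) by transfer and saturation. It implies the first.

(2) Let $s$ be the Hilbert point, and $S$ a smooth projective model of its locus, mapping to the Hilbert scheme. Let $\pi:\mathcal Z\to S$ be the universal family, of relative dimension $l$. The bundle $\bM$ given by (H4) satisfies $h_{\bM}(s)\approx0$. It remains to see that $M$ is big.

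On the variety $Y$ swept out by the family, write $jL=H+E$ with $H$ very ample and $E$ effective. Then
\[ j^{l+1}M=\pi_*(H^{l+1})+\sum_{i=0}^l\pi_*\bigl(E\cdot H^i(jL)^{l-i}\bigr). \]
The sum is pseudo-effective. The first term is big, since it is the pullback of an ample class under the generically injective map from $S$ to the Chow variety of $Y$.
\end{proof}

By (1), \emph{Proposition \ref{ram} remains true over a flat, with ``small'' in place of ``of height zero''}. Indeed one spreads the varieties out over the locus of $b$, and adjoins $b$ to the coordinates of $S$. This does not change the local rings at the generic point of $E$ and its image.

\begin{prop}\label{qe}
$\Sigma$ eliminates quantifiers, and is $\kappa$-saturated and totally transcendental. Independence in $\Sigma$ is algebraic independence over $K$, and $U(a/C)\le\delta(a/C)$. The canonical base of a type over a flat is the Hilbert point of its locus. Every imaginary is interalgebraic with a small tuple.
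\end{prop}

\begin{proof}
Let $D\subseteq V\times V'$ be constructible, and $\pi$ the projection to $V$. We show that $\pi(D\cap\Sigma)$ is the trace on $\Sigma$ of a constructible set, by noetherian induction on the $K$-closure $W$ of $D\cap\Sigma$. We may assume $W$ irreducible. Then $h(W)=0$, and $D$ contains a dense open subset of $W$. Take $U$ as in Proposition \ref{fiber}, shrunk so that all its fibers meet this open subset. For $y\in U\cap\Sigma$, the components of $W_y$ have infinitesimal height. So by (H1) and saturation, $y\in\pi(D\cap\Sigma)$. The rest of the projection comes from a proper closed subset of $W$, to which induction applies.

Thus types correspond to prime ideals, and the theory is totally transcendental. Given a type over a parameter set, choose a finite tuple $b$ of parameters over which its ideal is defined. The $K$-locus $W$ of $b$ together with a realization has $W\cap\Sigma$ dense, by consistency. So $h(W)=0$, and the type is realized by Lemma \ref{ext}(1).

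Algebraic independence is invariant, symmetric and transitive, and has finite and local character. It has the extension property by Lemma \ref{ext}(1). A type has only finitely many independent extensions, since its locus has finitely many components. These properties characterize non-forking.

Let $Z$ be the locus of $a$ over a flat. Its Hilbert point $s$ is small by Lemma \ref{ext}. The type of $a$ is the non-forking extension of its stationary restriction to $s$, and $s$ is definable over a Morley sequence. So $s$ is the canonical base. Finally, an imaginary $e$ definable over $a$ is interalgebraic with the canonical base of the strong type of $a$ over $e$.
\end{proof}

\begin{para}{\bf One-based types.}
A stationary type over $C$ is \emph{one-based} if, for every tuple $a$ of realizations and every $B\supseteq C$, the canonical base of $a$ over $B$ is algebraic over $Ca$. We recall three standard facts about types of finite rank; see \cite[Chapters 2 and 7]{Pi} and \cite{Wa}.

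\medskip\noindent
(S1) A minimal type $p$ over $C$ is one-based if and only if it is locally modular. This property is invariant under non-orthogonality. If it fails, there are $x,y\models p$ and $s$ such that $U(xy/Cs)=1$, $s$ is the canonical base of $xy$ over $Cs$, and $U(s/C)\ge2$.

\medskip\noindent
(S2) If all minimal types are locally modular, all types are one-based (Buechler). A type that is internal to a family of one-based types is one-based. So is the type of a tuple algebraic over realizations of one-based types.

\medskip\noindent
(S3) If $\tp(a)$ is not algebraic, there are a minimal type $p$ and a non-algebraic $a'\in\operatorname{acl}(a)$ such that $\tp(a')$ is internal to the conjugates of $p$.

\medskip
The following stabilizer argument will be used twice.
\end{para}

\begin{lem}\label{stab}
Let $G$ be a commutative algebraic group over $K$, and $C$ a flat. Let $t_1,t_2,t_3$ be small tuples, pairwise independent over $C$. Let $\alpha_i$ be rational maps to $G$, defined over $C$, with $\alpha_1(t_1)+\alpha_2(t_2)=\alpha_3(t_3)$. Let $u,u'$ be independent realizations of $\tp(t_1/C)$, and put $\gamma=\alpha_1(u)-\alpha_1(u')$. Then there are realizations $v_0,v_1,\dots$ of $\tp(t_3/C)$ with
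\[ \alpha_3(v_j)=\alpha_3(v_0)+j\gamma , \]
and the Weil heights of these points are bounded by a real number. If $G$ is $\Gm$ or an abelian variety, the canonical height of $\gamma$ is infinitesimal.
\end{lem}

\begin{proof}
Let $q=\tp(t_1t_2t_3/C)$; all independence is over $C$. Choose $v_0$ independent from $uu'$. Suppose $v_j$ is independent from $uu'$. By stationarity there is $w$ with $(u',w,v_j)\models q$, and we take it independent from $u$ over $u'v_j$. Then $u,u',w$ are independent. So there is $v_{j+1}$ with $(u,w,v_{j+1})\models q$, independent from $u'$ over $uw$. It is independent from $uu'$, and $\alpha_3(v_{j+1})=\alpha_3(v_j)+\gamma$.

Write $C=K(b)\alg$, with $\alpha_3$ defined over $K(b)$. The tuples $(b,v_j)$ are small generic points of one variety over $K$, on which $L$ is big. The height of a fixed rational map is $O(1+h)$ on a dense open set, and this gives the bound. For $\Gm$ or an abelian variety, it follows that the canonical height of $j\gamma$ is bounded independently of $j$.
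\end{proof}

\section{Tangency}\label{sec:tang}

We now prove Theorem \ref{dich}. Its first sentence is contained in Proposition \ref{qe}. Let $p$ be a minimal type over a flat $C$, and assume it is not locally modular. Loci are taken over $C$. Let $V$ be the locus of $p$, and $r=\dim V$.

Take $x,y,s$ as in (S1), with $s$ the Hilbert point of the locus $Z_s$ of $(x,y)$ over $C(s)\alg$. Since $U(s/C)\ge2$, the points $x$ and $y$ are independent over $C$, and neither is algebraic over $Cs$. They are interalgebraic over $Cs$, and $s$ is not algebraic over $Cxy$. Let $S$ and $Z$ be the loci of $s$ and $(x,y,s)$, and put $e=\dim S$. Then $\dim Z=e+r$, and the general fiber of $Z\to V^2$ has dimension $e-r>0$.

Over any parameter set containing $C$, a realization of $p$ has transcendence degree $0$ or $r$. If a small tuple $t$ is algebraic over $C$ and a tuple $a$ of realizations of $p$, then $\delta(t/C)=\delta(a/C)-\delta(a/Ct)$. Hence
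\begin{equation}\label{eq:mult}
r\ \text{ divides }\ \delta(t/C)\quad\text{for every such }t .
\end{equation}
This applies to $s$ and its conjugates over $C$, since a canonical base is algebraic over a Morley sequence.

Choose a smooth dense open $Z'\subseteq Z$ lying over the smooth parts of $V^\circ$ and $S^\circ$. Take it so that $Z'\to V^2$ is smooth and both maps $Z'\to V\times S$ are \'etale. This is possible in characteristic $0$. At a point $(x,y,s)$ of $Z'$, the tangent space to the fiber over $s$ is the graph of an isomorphism
\[ \theta(x,y,s):T_xV\to T_yV , \]
the \emph{slope}. It depends regularly on the point of $Z'$.

\begin{lem}\label{one}
We have $r=1$, and $\theta(x,y,s)$ is not defined over $C(x,y)\alg$.
\end{lem}

\begin{proof}
Let $s_1,s_2$ be independent realizations of $\tp(s/C(x,y)\alg)$. They are distinct. The locus $W$ of $(x,y,s_1,s_2)$ is small, of dimension $2r+2(e-r)=2e$.

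Suppose $(x,y)$ were not algebraic over $C(s_1,s_2)$. By minimality it would be generic over this field in both $Z_{s_1}$ and $Z_{s_2}$, forcing $s_1=s_2$. So $W\to S^2$ is generically finite, and therefore dominant.

Let $W'$ be the connected component of the smooth scheme $Z'\times_{V^2}Z'$ that contains $(x,y,s_1,s_2)$. It is open in $W$. The map $W'\to S^2$ fails to be \'etale exactly where
\[ \det\bigl(\theta(x,y,s_1)-\theta(x,y,s_2)\bigr)=0 . \]
In characteristic $0$ this determinant is not identically zero, which proves the second assertion.

The point $(x,y,s,s)$ is a specialization of $(x,y,s_1,s_2)$, so it lies in $W'$. The determinant vanishes there. Let $E$ be a component of its zero divisor through this point. Then $E$ dominates $Z$ under both projections. In particular its image in $V^2$ is all of $V^2$, which is small. By Proposition \ref{ram} over $C$, $E$ is small.

A small generic point of $E$ consists of two realizations of $p$ and two of $\tp(s/C)$. By \eqref{eq:mult}, $r$ divides $\dim E=2e-1$. It also divides $e$, so $r=1$.
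\end{proof}

\begin{proof}[Proof of Theorem \ref{dich}]
Let $x,y,z$ be independent realizations of $p$, and put $C'=C(x,y,z)\alg$. Choose $s_1,s_2,s_3$, independent over $C'$, such that each of
\[ (x,y,s_1),\qquad(y,z,s_2),\qquad(x,z,s_3) \]
realizes $\tp(xys/C)$. Choose $s_1$ independent from $z$ over $Cxy$, and similarly for the other two. Let $S_i$ be the locus of $s_i$ over $C'$.

Fix bases over $C'$ of the three tangent lines. The slopes become rational functions $\theta_i:S_i\dashrightarrow\Gm$, and they are non-constant by Lemma \ref{one}. Shrink each $S_i$ so that it lies in the appropriate fiber of $Z'$ and $\theta_i$ is a smooth morphism.

The locus $W$ of $(x,y,z,s_1,s_2,s_3)$ over $C$ is small, of dimension $3+3(e-1)=3e$. Consider its smooth open part where all three triples lie in $Z'$. A tangent vector to a fiber of $W\to S^3$ is a triple $(\xi,\eta,\zeta)$ with
\[ \eta=\theta_1\xi,\qquad \zeta=\theta_2\eta=\theta_3\xi . \]
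So $W\to S^3$ is \'etale exactly where $\theta_1\theta_2\ne\theta_3$. In particular it is dominant and generically finite.

Let $E'$ be a component of the hypersurface $\theta_1\theta_2=\theta_3$ in $S_1\times S_2\times S_3$. This hypersurface is non-empty. Its projection to any two factors is a base change of the remaining $\theta_i$, hence is smooth. So $E'$ dominates the product of any two factors.

Spreading $E'$ out over $V^3$ gives a divisor $E\subset W$ that dominates $V^3$, along which $W\to S^3$ is not \'etale. By Proposition \ref{ram}, $E$ is small. By Lemma \ref{ext}(1), so is $E'$.

Let $(t_1,t_2,t_3)$ be a small generic point of $E'$ over $C'$. Its coordinates are pairwise independent, and $\theta_1(t_1)\theta_2(t_2)=\theta_3(t_3)$. Lemma \ref{stab}, applied to $\Gm$, shows that
\[ \gamma=\theta_1(u)/\theta_1(u')\in\kk \]
for independent realizations $u,u'$ of $\tp(t_1/C')$. The element $\gamma$ is transcendental over $C'$. It is algebraic over $C'$ and finitely many realizations of $p$. Hence $p$ is non-orthogonal to $\kk$.

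Finally let $F$ be a number field. By Zhang's theorem \cite{Z1}, the subvarieties of $\Gm^m$ of height zero are the torsion cosets. So the definable subsets of the powers of the group $\kk\setminus\{0,\infty\}$ are Boolean combinations of cosets, and $\kk$ is one-based. By (S1) all minimal types are then locally modular, and by (S2) $\Sigma$ is one-based.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mod}]
Let $(Z_s)$ be a small family sweeping out $Y$. By saturation there is $s\in S(K^*)$, generic over $K$, with $h(Z_s)\approx0$. By Lemma \ref{ext}, $s$ is a small tuple, and $Z_s$ has a small point $x$ generic over $K(s)$. The canonical base of $x$ over $s$ is $s$. As $\tp(x)$ is one-based, $s\in K(x)\alg$. Hence
\[ \dim S+l=\delta(x,s/K)=\delta(x/K)=\dim Y . \qedhere \]
\end{proof}

This proof works in any height variety. It also works over a function field, whenever the generic small type of $Y$ is one-based.

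\section{Primitive dynamics}

Assume that $(X,f)$ is strongly primitive. Let $x\in\Sigma(X)$ be generic over $K$, and put $\Omega=K(x)\alg$. Choose $\sigma\in\operatorname{Aut}(\Omega/K)$ with $\sigma(x)=f(x)$.

The map $\sigma$ preserves small tuples and their types. Indeed, let $a$ be a small tuple from $\Omega$. The locus of $(x,a)$ has height zero and is generically finite over $X$. The pair $(f(x),\sigma a)$ is another generic point of it, and $f(x)$ is small. So $\sigma a$ is small by Proposition \ref{fiber}, and has the type of $a$ by quantifier elimination. The same applies to $\sigma^{-1}$.

\emph{A flat $A\subseteq\Omega$ that is invariant under a power $\sigma^j$, $j\geq 1$, equals $K$ or $\Omega$.} To see this, let $Z_s$ be the locus of $x$ over $A$, with Hilbert point $s$. Since $s$ is algebraic over $x$, the family given by the locus of $s$ is a web on $X$. Moreover $f^j(Z_s)=Z_{\sigma^js}$. So $\dim Z_s$ is $0$ or $n$.

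\begin{prop}\label{prim}
Either $\tp(x)$ is one-based, or $F$ is a function field and $(X,f)$ descends.
\end{prop}

\begin{proof}
By Theorem \ref{dich} we may assume $F$ is a function field. Let $A\subseteq\Omega$ be the flat generated by the small tuples of one-based type. Let $B\subseteq\Omega$ be the flat generated by those of type almost internal to $\kk$. Both are $\sigma$-invariant. By (S2), (S3) and Theorem \ref{dich}, one of them is larger than $K$, and hence equals $\Omega$. If $A=\Omega$ we are done, so assume $B=\Omega$.

Then $x$ is algebraic over a set independent from $x$ and a tuple from $\kk$. Replace that set by a Morley sequence in the type, over it, of $x$ and the tuple. We obtain $x\in K(b,e)\alg$. Here $b=(x_1,\dots,x_m)$ is generic in $X^m$ and independent from $x$, and $e\in\kk^q$. We may take $e$ algebraically independent over $K(b)$.

The locus $W$ of $(b,e,x)$ has height zero. It is generically finite over $X^m\times(\Pp^1)^q$ and dominates $X^m\times X$. By Proposition \ref{fiber},
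\[ \hh(x)\le c\,(\hh(b)+h(e)) \]
holds on a dense open subset of $W$. Specialize $b$ to a general preperiodic point of $X^m(K)$. A component of the fiber is a variety $\Gamma\subseteq(\Pp^1)^q\times X$ that dominates $X$, and is dominant and generically finite over $(\Pp^1)^q$. Its points above a general $e_0\in k^q$ have $\hh=0$. Their orbits therefore have Weil height bounded independently of $e_0$.

Let $(e',x')$ be a generic point of $\Gamma$, and put $k'=k(e')\alg$. Then $x'$ is rational over a finite extension $F'$ of $k'F$, which is the function field of a curve over $k'$. For each $j$, the Weil height of $f^j(x')$ in $F'$ is the degree of a line bundle on that curve. This degree is preserved by a general specialization of $e'$ to $k^q$. So the orbit of $x'$ has bounded height. It is therefore a limited subset of $X(F')$ in the sense of \cite{CH}.

This orbit is dense. Indeed its closure has a periodic component containing some $f^j(x')$. That component has a dense set of periodic points \cite{Fk}. Periodic points of $f$ are isolated, hence defined over $K$, so the component is defined over $K$. As $f^j(x')$ is generic over $K$, the component is $X$.

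The system remains primitive over $F'$, since an invariant fibration would specialize to one over $K$. By \cite[Theorem 1.11]{CH} (see also \cite{GV}), $(X,f)$ is birationally conjugate to a dynamics defined over $k'$. Specializing $k'$ to $k$ shows that $(X,f)$ descends.
\end{proof}

Theorem \ref{desc} follows, by the proof of Theorem \ref{mod}. Indeed a small generic point of the union of the family is a tuple of realizations of $\tp(x)$.

\begin{para}{\bf Groups.}
From now on assume that $\tp(x)$ is one-based. Consider the flats generated by tuples of one-based type. Any two of them are independent over their intersection, which is again such a flat. So they form a modular lattice, in which every element has finite length. Its atoms are generated by realizations of minimal types.

Call an atom $A$ \emph{group-like} if it belongs to a triangle, that is, to a set of three distinct atoms each contained in the join of the other two. This depends only on the type of a generator.

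\emph{If an atom $A$ is not group-like and lies in a join of atoms, it equals one of them.} Otherwise take independent atoms $B_1,\dots,B_j$ whose join contains $A$, with $j\ge2$ minimal. By modularity, $(A\vee B_1)\cap(B_2\vee\dots\vee B_j)$ is an atom. It forms a triangle with $A$ and $B_1$.
\end{para}

\begin{lem}\label{group}
A group-like atom $A\subseteq\Omega$ is generated by a small generic point of $\Gm$ or of an abelian variety over $K$.
\end{lem}

\begin{proof}
Let $a_1,a_2,a_3$ generate the atoms of a triangle, with $a_1$ generating $A$. Let $(a_1',a_2')$ be an independent copy of $(a_1,a_2)$ over $K(a_3)\alg$. The four atoms generated by $a_1,a_2,a_1',a_2'$ span an element of length $3$, and no three of them are collinear. By modularity this quadrangle has its three diagonal points, one of them generated by $a_3$. All seven atoms have the same transcendence degree, so they form an abelian group configuration in the field $K^*$.

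By the abelian group configuration theorem \cite[Theorem C.1]{BHM}, there are a connected commutative algebraic group $G$ and generic points $\alpha_i$ of $G$, interalgebraic with the $a_i$, such that $\alpha_1+\alpha_2=\alpha_3$. The theorem gives this over an extension of $K$, and we specialize to the algebraically closed field $K$. We may thus apply Lemma \ref{stab} to $t_i=(a_i,\alpha_i)$, for $G$ or any quotient of $G$.

Suppose $G$ is a vector group, and project to $\mathbb G_a$. Then $\gamma\ne0$, and the elements $j\gamma$ have bounded height. Over a number field this is impossible, because $\log j\le h(j\gamma)+h(\gamma)$.

Over a function field the integers lie in $\kk$, so the tuples $(j,u,u',v_0,v_j)$ are small. Some component of their $K$-closure dominates the first coordinate. A small generic point of this component gives a transcendental $\lambda\in\kk$ of the form
\[ \lambda=\frac{\alpha_3(v')-\alpha_3(v)}{\alpha_1(w)-\alpha_1(w')}, \]
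where $v,v',w,w'$ realize one-based types. Then $\tp(\lambda)$ is one-based. But $\kk\setminus\{\infty\}$ is now an infinite field, so this is a contradiction.

By Chevalley's theorem, $G$ therefore has a non-trivial quotient $G'$ that is $\Gm$ or an abelian variety. Let $\alpha$ be the image of $\alpha_1$, and $(x',\alpha')$ an independent copy of $(x,\alpha)$. By Lemma \ref{stab}, $\alpha-\alpha'$ is small for the canonical height $\hh_{G'}$. Let $\tilde X$ be the locus of $(x,\alpha)$. By Proposition \ref{fiber},
\[ \hh_{G'}(\alpha-\alpha')\le c\,(\hh(x)+\hh(x')) \]
holds on a dense open subset of $\tilde X^2$. Specialize $(x',\alpha')$ to a general point $(x_0,\alpha_0)\in\tilde X(K)$ with $x_0$ preperiodic. Then $\alpha-\alpha_0$ is a small generic point of $G'$. It generates a flat contained in $A$ and larger than $K$, so it generates $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{triv}]
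By Proposition \ref{prim}, $\tp(x)$ is one-based. The join of the group-like atoms in $\Omega$ is $\sigma$-invariant. If it were $\Omega$, we could write $\Omega$ as a join of independent group-like atoms. Lemma \ref{group} would then show that $(X,f)$ is of group type.

So no atom in $\Omega$ is group-like. Distinct atoms in $\Omega$ are therefore independent, and there are finitely many of them. Each is fixed by a power of $\sigma$. Hence $\Omega$ is itself an atom, and $\tp(x)$ is minimal.

(1) A small family sweeping out $X$ with $0<l<n$ would give a non-algebraic forking extension of $\tp(x)$. So there is none. Arguing as in Corollary \ref{cor}(2), for each $d_1$ we find $\e_1>0$ and a proper closed set $Y$ with the following property: every subvariety of degree at most $d_1$, dimension strictly between $0$ and $n$, and height $<\e_1$ lies in $Y$.

Let $Z\not\subseteq Y$ be a proper subvariety of positive dimension and degree at most $d_1$. By Theorem \ref{unif}, its points of height $<c\,\e_1$ lie on a hypersurface section of bounded degree. Repeat this for the components of the section that are not contained in $Y$. After at most $n$ steps only a bounded number of points remain. All the degrees that occur are bounded in terms of $d_0$ by Theorem \ref{unif} alone, so $d_1$ can be chosen in advance.

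(2) Let $(x_1,\dots,x_m)$ be a small generic point of the subvariety $Z$. Each $x_i$ realizes $\tp(x)$, so it generates an atom that is not group-like. The distinct atoms among these are independent. If there are $j$ of them, then $\dim Z=jn$.

Whenever $x_i$ and $x_{i'}$ generate the same atom, their locus is a correspondence of height zero. Intersect the pullbacks of these correspondences to $X^m$. A component of the intersection that contains $Z$ has dimension at most $jn$, and so equals $Z$.
\end{proof}

\begin{question}
In Theorem \ref{triv}, is every correspondence of height zero in $X\times X$ preperiodic under $f^a\times f^b$ for some $a,b\ge1$? Does Theorem \ref{dich} hold in positive characteristic? Section \ref{sec:tang} uses characteristic $0$ to know that the slopes vary and that generically finite maps are generically \'etale.
\end{question}

\end{document}
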